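\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\def\C{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Kodaira dimension and entropy\\[2mm]
of complex structures on the six-sphere}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
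\end{center}

{\small \hspace{0.05\linewidth}
\begin{minipage}[t]{0.85\linewidth}
{\bf Abstract.}
A complex six-sphere is a complex manifold diffeomorphic to $S^6$.
Such a manifold has no holomorphic 3-forms, and its automorphisms act
trivially on cohomology. We prove that there are infinitely many complex
six-spheres of Kodaira dimension zero. Each of them carries a holomorphic
action of $\C^*$ in which every element outside the unit circle has positive
topological entropy. The construction starts from a projective K3 surface
which contains a smooth rational curve and has an automorphism $\phi$ such
that $\phi^*-\Id$ is invertible on the second integral cohomology. These data
define a threefold with torsion canonical bundle. The sphere is obtained from
it by replacing an elliptic curve with a Hopf surface.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{Complex structures on the six-sphere}

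The only spheres of positive dimension with an almost complex structure are
$S^2$ and $S^6$. Whether $S^6$ has an integrable one was known as the Hopf
problem. Such structures were found in 2026. We refer to Engel \cite{En},
Viaclovsky \cite{Vi} and the references there for the constructions and their
history. The manifolds in these papers are fibred over $\C P^1$, with general
fibre a two-dimensional complex torus.

We call a complex manifold diffeomorphic to $S^6$ a {\bf complex six-sphere}.
One would like to know where these manifolds lie in the classification of
compact complex threefolds. Its first invariant is the {\bf Kodaira dimension}
$\kappa(X)$, the order of growth of $\dim H^0(X,K_X^n)$. It equals $-\infty$
when all these spaces vanish for $n>0$, and $0$ when their largest dimension
is one.

Topology gives two restrictions. A holomorphic 3-form $\Omega$ on a complex
six-sphere $X$ is closed, hence exact. Then $\int_X\Omega\wedge\bar\Omega=0$,
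so $\Omega=0$. Moreover, a torsion line bundle on a simply connected manifold
is trivial, so no positive power of $K_X$ is trivial. Neither argument applies
to pluricanonical forms with zeros.

\begin{question}\label{q_kodaira}
Can a complex six-sphere have non-negative Kodaira dimension? Can it have
Kodaira dimension zero?
\end{question}

\subsection{Entropy of holomorphic automorphisms}

By the theorems of Gromov and Yomdin (\cite{Gr}, \cite{Yo}), the topological
entropy of an automorphism of a compact K\"ahler manifold is the logarithm of
its spectral radius on cohomology. In particular, holomorphic flows on such
manifolds have zero entropy. The K\"ahler assumption is needed, as one sees
from the diagonal flow on a compact quotient of $SL(2,\C)$ (see \cite{Gh}).
In that example the fundamental group has exponential growth.

On a sphere, neither cohomology nor the fundamental group can produce entropy.
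The automorphism group is also known to be small: Huckleberry, Kebekus and
Peternell \cite{HKP} showed that it has no open orbit.

\begin{question}\label{q_entropy}
Can an automorphism of a complex six-sphere have positive topological entropy?
\end{question}

We know of no answer to either question in the literature. In this paper both
are answered affirmatively. We do not decide whether positive Kodaira
dimension occurs.

\subsection{Threefolds built from surface automorphisms}

An automorphism of a K3 surface defines a flat bundle over an elliptic curve.
Magn\'usson \cite{Mag} used such bundles as a source of non-K\"ahler
manifolds. One can twist the construction by a line bundle $M$ on the surface,
together with a map between $M$ and its pullback which vanishes along a curve.
For a translation on an elliptic surface, this is the setting of Engel
(\cite[Sections 2, 3 and Remark 8.5]{En}), which is the work closest to ours.
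We use the same kind of gluing for a K3 automorphism of positive entropy. In
symplectic geometry, a closed chain of K3 quotients appears in Tolman's
non-Hamiltonian circle action \cite{To}.

The resulting threefold has fundamental group $\Z$. To kill this group we
replace an elliptic curve with a Hopf surface. Tsuji \cite{Ts} used a surgery
of this type to pass from Hopf threefolds to complex structures on
$S^3\times S^3$. We need a version which does not require a linearization near
the curve. It is obtained by extending an almost complex structure and applying
the Newlander--Nirenberg theorem, a device familiar from local holomorphic
dynamics (see \cite{Mal}).

The K3 automorphism is constructed by the lattice methods of Gross and McMullen
(\cite{GM}, \cite{Mc}), combined with Kneser's neighbours \cite{Kn}. Divisors
are controlled by an exact semipositive form, as in \cite{Ve} and \cite{OV}.

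\subsection{Six-spheres of Kodaira dimension zero: main results}

Our first result answers Question \ref{q_kodaira}.

\begin{theorem}\label{intro_kodaira}
There are infinitely many pairwise non-isomorphic complex six-spheres $X$ with
$\kappa(X)=0$. Each of them contains exactly one irreducible divisor. It is a
Hopf surface $H$, and $K_X^{18}\cong\mathcal O(mH)$ for some $m>0$.
\end{theorem}

\begin{proof} Theorem \ref{main}. \end{proof}

The same manifolds answer Question \ref{q_entropy}.

\begin{theorem}\label{intro_entropy}
Each of these manifolds carries a holomorphic action of $\C^*$ with a fixed
point, such that every $\tau\in\C^*$ with $|\tau|\neq1$ acts with positive
topological entropy.
\end{theorem}

\begin{proof} Theorem \ref{entropy}. \end{proof}

\begin{corollary}
The smooth manifold $\C P^3$ has a complex structure of Kodaira dimension zero
which admits automorphisms of positive entropy.
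\end{corollary}

\begin{proof}
Blow up a fixed point of $X$. The result is diffeomorphic to $\C P^3$ and has
the same plurigenera as $X$. The action lifts, and lifting does not decrease
entropy.
\end{proof}

Here is an outline of the argument. In Section \ref{sec_k3} we find a K3
surface $S$, an automorphism $\phi$ with $\phi^*-\Id$ invertible on
$H^2(S,\Z)$, a smooth rational curve $E\subset S$ and a fixed point
$o\notin E$.

Invertibility is used first to find a line bundle $M$ with
$\phi^*M\cong M\otimes\mathcal O(E)$. In Section \ref{sec_susp} this gives a
compact threefold $Y$ with torsion canonical bundle and a $\C^*$-action. The
fixed set is $E$, so $\chi(Y)=2$. The point $o$ gives an elliptic curve
$C\subset Y$. Invertibility is then used again, to show that $[C]$ generates
$H_2(Y,\Z)$.

The surgery of Section \ref{sec_surgery}, performed along $C$, kills both
$\pi_1(Y)$ and $H_2(Y,\Z)$, and leaves a homotopy sphere. The pluricanonical
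form and the $\C^*$-action survive it. The real flow of this action has a
return map covering $\phi$, which accounts for the entropy. These last steps
are carried out in Section \ref{sec_proof}.

\section{Preliminaries}

Homology has integer coefficients. A {\bf root} of an even lattice is a vector
of square $-2$. We write $U$ for the even unimodular lattice of signature
$(1,1)$, and take $E_8$ to be negative definite.

\subsection{Trace forms}

Let $F\in\Z[x]$ be an irreducible monic polynomial of the form
$F(x)=x^dQ(x+x^{-1})$, where $Q\in\Z[y]$ has degree $d$ and only real roots.
The ring $\Z[x]/(F)$ has an involution $\bar x=x^{-1}$, and we put
$y=x+x^{-1}$.

\begin{proposition}[\cite{GM}]\label{trace}
Assume that $|F(1)|=|F(-1)|=1$, and let $\delta$ be a unit of $\Z[y]/(Q)$. Then
\[
\langle a,b\rangle=\Tr_{\Q(x)/\Q}\frac{\delta\,a\bar b}{Q'(y)}
\]
is an even unimodular form on $\Z[x]/(F)$, invariant under multiplication by
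$x$. Over $\R$ it is an orthogonal sum of planes, one for each root $y_j$ of
$Q$. The plane is indefinite if $|y_j|>2$. If $|y_j|<2$, it is definite, with
the sign of $\delta(y_j)/Q'(y_j)$.
\end{proposition}

\begin{proof}
By Euler's formula, the dual of $\Z[x]/(F)$ under the trace pairing is
generated by $1/F'(x)$. We have $F'(x)=x^d(1-x^{-2})Q'(y)$, and $x$, $x\pm1$
are units. Hence the form is integral and unimodular. Since $a\bar a\in\Z[y]$,
Euler's formula for $Q$ shows that
\begin{equation}\label{square}
\langle a,a\rangle=2\sum_{j=1}^d\frac{(\delta\,a\bar a)(y_j)}{Q'(y_j)}
\end{equation}
is even. The $j$-th summand is a multiple of the norm form of
$\R[x]/(x^2-y_jx+1)$, which gives the signature.
\end{proof}

\subsection{K3 surfaces and their automorphisms}

The next statement combines the surjectivity of the period map, the description
of the K\"ahler cone and the Torelli theorem.

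\begin{proposition}[{\cite[Chapters 7 and 8]{Hu}}]\label{torelli}
Let $\Lambda$ be an even unimodular lattice of signature $(3,19)$. Let
$\sigma\in\Lambda\otimes\C$ satisfy $\langle\sigma,\sigma\rangle=0$ and
$\langle\sigma,\bar\sigma\rangle>0$. Consider the set of real vectors of
positive square in $\sigma^\perp$ which are orthogonal to no root of
$\Lambda\cap\sigma^\perp$, and let $\mathcal K$ be one of its components.
Then there is a K3 surface $S$ with $H^2(S,\Z)=\Lambda$, $H^{2,0}(S)=\C\sigma$
and K\"ahler cone $\mathcal K$. Every isometry of $\Lambda$ which preserves
$\C\sigma$ and $\mathcal K$ is induced by an automorphism of $S$.
\end{proposition}

\begin{proposition}[\cite{Ca}]\label{cantat}
Let $\phi$ be an automorphism of a projective K3 surface, with spectral radius
$\rho>1$ on $H^2$. There are closed positive $(1,1)$-currents $T^\pm$ with
continuous local potentials, such that $\mu=T^+\wedge T^-$ is a
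$\phi$-invariant mixing probability measure of entropy $\log\rho$.
\end{proposition}

The measure $\mu$ has no atoms, being ergodic of positive entropy. By the
Chern--Levine--Nirenberg inequalities (\cite[Chapter III, \S3]{De}),
plurisubharmonic functions which are not identically $-\infty$ are locally
$\mu$-integrable. Therefore
\begin{equation}\label{integrable}
\log|s|\in L^1(\mu)
\end{equation}
for every non-zero holomorphic section $s$ of a Hermitian line bundle.

\section{An automorphism of a K3 surface}\label{sec_k3}

This section is devoted to the following statement.

\begin{theorem}\label{k3}
There are a projective K3 surface $S$ with a holomorphic symplectic form
$\sigma$, and an automorphism $\phi$ of $S$, such that:
\begin{description}
\item[(i)] $\phi^*-\Id$ is invertible on $H^2(S,\Z)$;
\item[(ii)] $\phi^*\sigma=\epsilon\sigma$, where $\epsilon=e^{2\pi i/18}$;
\item[(iii)] the spectral radius of $\phi^*$ is greater than $1$;
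\item[(iv)] there are a smooth rational curve $E\subset S$ and a fixed point
$o\notin E$.
\end{description}
\end{theorem}

\subsection{An isometry of the K3 lattice}

We apply Proposition \ref{trace} twice. The first polynomial is Lehmer's:
\begin{align*}
F_1(x)&=x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1,\\
Q_1(y)&=(y+1)^2(y-1)(y^2-4)-1.
\end{align*}
Here $F_1(\pm1)=\mp1$. The discriminant of $Q_1$ is $36497$, and its roots are
\[
y_1\approx2.026,\quad y_2\approx0.914,\quad y_3\approx-0.585,\quad
y_4\approx-1.469,\quad y_5\approx-1.887.
\]
Write $y_1=\lambda+\lambda^{-1}$ with $\lambda>1$. The formula for $Q_1$ shows
that $y\pm1$ and $y\pm2$ are units of $\Z[y]/(Q_1)$. So is $y^2+y-1$, because
$Q_1\equiv y+2$ modulo $y^2+y-1$. Take $\delta_1=(y+1)(y^2+y-1)$. Its signs at
$y_2,\dots,y_5$ are $+,-,+,-$, opposite to those of $Q_1'$. We obtain an even
unimodular lattice $L_1=\Z[x]/(F_1)$ of signature $(1,9)$. Note that
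$x^5-1=x^2(x-1)(y^2+y-1)$ is a unit of this ring.

The second polynomial is the cyclotomic polynomial $F_2(x)=x^{12}-x^6+1$ of
order $36$, with $F_2(\pm1)=1$. Take $\delta_2=(y^2-1)(y^2+y-1)$. This is a
unit: the first factor divides $x^6-1=x^{12}$, and the second divides $x^5-1$,
a conjugate of the unit $x-1$. The roots of $Q_2$ are $2\cos\theta$, and the
signs are as follows.
\[
\begin{array}{c|cccccc}
\theta&10^\circ&50^\circ&70^\circ&110^\circ&130^\circ&170^\circ\\ \hline
Q_2'&+&-&+&-&+&-\\
\delta_2&+&+&-&+&-&+
\end{array}
\]
We obtain an even unimodular lattice $L_2=\Z[x]/(F_2)$ of signature $(2,10)$.

Let $f$ be the isometry of $\Lambda_0=L_1\oplus L_2$ which multiplies $L_1$ by
$x^5$ and $L_2$ by $x^2$. Since $x^5-1\in L_1$ and $x^2-1\in L_2$ are units,
\begin{equation}\label{det}
\det(f-\Id)=\pm1.
\end{equation}

To make $f$ preserve a K\"ahler cone, we modify the lattice at the prime
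$p=181$. One has
\[
F_1(4)=181\cdot7121,\qquad 32^6\equiv49\pmod{181},\qquad 49^2-49+1=13\cdot181.
\]
Hence there are ring homomorphisms $\psi_j\colon L_j\to\F_p$ with
$\psi_1(x)=4$ and $\psi_2(x)=32$. Put $L=\ker\psi_1$.

\begin{lemma}\label{neighbour}
There is an $f$-invariant even unimodular lattice
$\Lambda\subset\Lambda_0\otimes\Q$ of rank $22$ with
$\Lambda\cap(L_1\otimes\Q)=L$.
\end{lemma}

\begin{proof}
Let $\psi=\psi_1+\psi_2\colon\Lambda_0\to\F_p$ and $K=\ker\psi$. Since
$4^5=32^2\equiv119$, we have $\psi\circ f=119\,\psi$, so $f(K)=K$. Choose
$v\in\Lambda_0$ with $\langle v,\cdot\rangle\equiv\psi$ modulo $p$. Then
$f^{-1}v\equiv119\,v$. As $119^2\equiv43\not\equiv1$, the number
$\langle v,v\rangle$ is divisible by $p$. Adding an element of $p\Lambda_0$ to
$v$, we make it divisible by $p^2$. The lattice
\[
\Lambda=K+\Z\,\frac vp
\]
is even. It is unimodular, because $K$ has index $p$ both in $\Lambda$ and in
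$\Lambda_0$.

Write $fv=jv+pa$, where $a\in\Lambda_0$ and $j$ is prime to $p$. Comparing the
squares of both sides modulo $p^2$ gives $a\in K$. Thus $f(v/p)\in\Lambda$, and
$\Lambda$ is $f$-invariant.

Finally, suppose that $k+nv/p\in L_1\otimes\Q$ with $k\in K$. The
$L_2$-component of $v$ is not divisible by $p$, since $\psi_2\neq0$. Hence $p$
divides $n$, and the vector lies in $K\cap L_1=L$.
\end{proof}

\subsection{Roots of the Picard lattice}

Let $\Pi\subset L\otimes\R$ be the indefinite plane which corresponds to $y_1$.
The eigenvalues of $f$ on $\Pi$ are $\lambda^{\pm5}$.

\begin{lemma}\label{walls}
No root of $L$ is orthogonal to a vector of positive square in $\Pi$.
\end{lemma}

\begin{proof}
For a root $r\in L$, put $t_j=(\delta_1r\bar r)(y_j)/Q_1'(y_j)$. These numbers
are non-zero, $t_2,\dots,t_5$ are negative, and $\sum t_j=-1$ by
\eqref{square}. The norm of $r$ is divisible by $181$, because $L$ is an ideal
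of index $181$. Therefore
\[
|t_1\cdots t_5|\geq\frac{181}{36497}>5^{-5}.
\]
If $t_1$ were negative, this would contradict the inequality of arithmetic and
geometric means. So the projection of $r$ to $\Pi$ has positive square $2t_1$.
Two vectors of positive square in an indefinite plane are never orthogonal.
\end{proof}

\begin{lemma}\label{tworoots}
The lattice $L$ contains two orthogonal roots.
\end{lemma}

\begin{proof}
Let $N$ be an even lattice of rank at least $2$, with discriminant prime to
$p$. We claim that every homomorphism $\psi\colon U\oplus N\to\F_p$ vanishes on
a root which lies in a copy of $U$. Let $e,e'$ be the standard isotropic basis
of $U$. If $\psi(e)=\psi(e')=0$, take $e-e'$. Otherwise we may assume that
$\psi(e')\neq0$. For $z\in N$, the vector
\[
r(z)=e-\bigl(1+\tfrac12\langle z,z\rangle\bigr)e'+z
\]
is a root, and together with $e'$ it spans a copy of $U$. The function
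$\psi(r(z))$ on $N/pN$ is a quadratic polynomial in at least two variables,
with non-degenerate quadratic part. It therefore takes every value in $\F_p$,
which proves the claim.

Applying the claim to $L_1\cong U\oplus E_8$, we get a root $r_1\in L$. Its
orthogonal complement in $L_1$ is $\Z g\oplus E_8$, with
$\langle g,g\rangle=2$. If $a,b\in E_8$ are roots with $\langle a,b\rangle=1$,
then $g+a$ and $b$ span a copy of $U$. So this complement is $U\oplus N$, with
$N$ of rank $7$ and discriminant $\pm2$. The claim now gives the second root.
\end{proof}

\subsection{Construction of the automorphism}

\begin{proof}[Proof of Theorem \ref{k3}]
Let $\sigma\in L_2\otimes\C$ be an eigenvector of $x$ with eigenvalue
$e^{2\pi i/36}$. It is isotropic, $\langle\sigma,\bar\sigma\rangle>0$ by the
table of signs, and $f\sigma=\epsilon\sigma$. As $F_2$ is irreducible, no
non-zero vector of $L_2\otimes\Q$ is orthogonal to $\sigma$. Lemma
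\ref{neighbour} gives $\Lambda\cap\sigma^\perp=L$.

Let $\Pi^+$ be a component of the set of vectors of positive square in $\Pi$.
By Lemma \ref{walls}, it lies in a single component $\mathcal K$ as in
Proposition \ref{torelli}. The isometry $f$ preserves $\Pi^+$, hence
$\mathcal K$. We obtain a K3 surface $S$ with Picard lattice $L$, and an
automorphism $\phi$ with $\phi^*=f$. The surface is projective, since $L$ has
signature $(1,9)$. Property (i) follows from \eqref{det}, and (ii), (iii) hold
by construction.

The holomorphic Lefschetz number of $\phi$ is $1+\bar\epsilon\neq0$, so there
is a fixed point $o$. For (iv) it suffices to find two disjoint smooth rational
curves, since one of them misses $o$.

Let $r_1,r_2\in L$ be orthogonal roots. The only roots in their rational span
are $\pm r_1,\pm r_2$. Choose a class $h\in L$ of positive square which is
orthogonal to these four roots and to no others. After applying to $h,r_1,r_2$
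an element of the Weyl group and changing signs, we may assume that $h$ is nef
and that $r_1,r_2$ are effective. Every component of a divisor in the class
$r_j$ is orthogonal to $h$. By the Hodge index theorem and adjunction, it is a
smooth rational curve, and so its class is $r_1$ or $r_2$. Thus $r_1$ and $r_2$
are the classes of two disjoint smooth rational curves.
\end{proof}

\section{The twisted suspension}\label{sec_susp}

From now on, $S,\sigma,\phi,E,o$ are as in Theorem \ref{k3}.

\subsection{Definition of the twisted suspension}

The class $e=(\phi^*-\Id)^{-1}[E]$ is integral and of type $(1,1)$. It is
primitive, because $[E]$ has square $-2$ and so is primitive. Let $M$ be the
line bundle with $c_1(M)=e$. Then $\phi^*M\otimes M^*\cong\mathcal O(E)$, and
the section of this bundle with divisor $E$ is a family of linear maps
\[
s(x)\colon M_x\longrightarrow M_{\phi(x)},\qquad x\in S.
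\]
Fix a Hermitian metric on $M$, and let $P\subset M$ be the unit circle bundle.
Multiplying $s$ by a constant, we arrange that $|s|<1/4$ everywhere, and that
the scalar $s(o)$ equals $e^{-\ell}$ with $\ell>0$.

In the total space of $\phi^*M\oplus M^*$, consider
\[
W=\bigl\{(x,u,v)\ \big|\ u\in M_{\phi(x)},\ v\in M_x^*,\
u\otimes v=s(x),\ |u|\leq1,\ |v|\leq1\bigr\}.
\]
The hypersurface $uv=s(x)$ is smooth, because $E$ is smooth and reduced. Hence
$W$ is a compact complex threefold with two disjoint boundary components,
$\{|u|=1\}$ and $\{|v|=1\}$. The holomorphic maps
\[
\alpha(x,u,v)=u\in M_{\phi(x)},\qquad \beta(x,u,v)=v^{-1}\in M_x
\]
identify the disjoint collars $\{|u|>1/2\}$ and $\{|v|>1/2\}$ with the halves
$\{|w|\leq1\}$ and $\{|w|\geq1\}$ of the annulus bundle
\[
\mathcal A=\{w\in M\ |\ 1/2<|w|<2\}.
\]

\begin{definition}
The {\bf twisted suspension} $Y$ is obtained from $W$ by identifying both
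boundary components with $P$, by means of $\alpha$ and $\beta$. It is a compact
complex threefold, covered by $\mathcal A$ and the interior of $W$.
\end{definition}

The vector field $u\partial_u-v\partial_v$ on $W$ agrees with $w\partial_w$ on
both halves of $\mathcal A$, and defines a holomorphic vector field $\xi$ on
$Y$. Its flow in imaginary time preserves $W$ and has period $2\pi i$. Thus
$\xi$ generates an action of $\C^*$. The fixed set is the curve
$\{u=v=0\}\cong E$, and every other orbit meets $P$.

We record the return map of the real flow. If $x\notin E$ and $w\in P_x$, then
the trajectory $e^tw$, $t>0$, first returns to $P$ at the time $r(x)$ and at
the point $\Phi(w)$, where
\begin{equation}\label{return}
r(x)=-\log|s(x)|,\qquad \Phi(w)=\frac{s(x)w}{|s(x)|}\in P_{\phi(x)}.
\end{equation}

\begin{lemma}\label{forms}
The bundle $K_Y^{18}$ is trivial. The pullback of $\sigma\wedge\bar\sigma$ to
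$W$ descends to a smooth closed $(2,2)$-form $\vartheta$ on $Y$. It is
non-negative on every complex tangent plane, and vanishes on such a plane only
if the plane contains $\xi$.
\end{lemma}

\begin{proof}
The form $\Omega=\sigma\wedge du/u=-\sigma\wedge dv/v$ does not depend on the
local trivializations of the line bundles. Up to sign, it is the Poincar\'e
residue of $\sigma\wedge du\wedge dv/(uv-s)$. So it is holomorphic and nowhere
zero on $W$. The form $\sigma\wedge dw/w$ on $\mathcal A$ pulls back to
$\Omega$ under $\beta$, and to $\epsilon\Omega$ under $\alpha$. Hence
$\Omega^{\otimes18}$ descends to $Y$. So does $\sigma\wedge\bar\sigma$, because
$|\epsilon|=1$. The last assertion follows from $\sigma=\iota_\xi\Omega$.
\end{proof}

Choose coordinates $z=(z_1,z_2)$ on $S$ centred at $o$, and trivialize $M$
there. Over this chart, $W$ has coordinates $(z,w)$ with $w=v^{-1}$, and the
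gluing is $(z,w)\sim(\phi(z),s(z)w)$. The fibre of $W$ over $o$ is an annulus,
which closes up in $Y$ to an elliptic curve $C=\C^*/\langle e^{-\ell}\rangle$.

Put $w=e^{-\ell\eta}$, $b=2\pi/\ell$ and $A=d_o\phi$. Then
$C=\C/(\Z+ib\Z)$, and its normal bundle is
\begin{equation}\label{normal}
\nu=(\C^2\times\C)/\!\sim,\qquad (z,\eta)\sim(Az,\eta+1)\sim(z,\eta+ib).
\end{equation}
The functions $(z,\eta)$ are also local holomorphic coordinates on $Y$ along
$C$. In these coordinates, $\xi=-\ell^{-1}\partial_\eta$.

\subsection{Homology of the twisted suspension}

\begin{proposition}\label{homology}
We have $\chi(Y)=2$. The group $\pi_1(Y)$ is infinite cyclic, generated by the
loop $\eta\in[0,1]$ in $C$. The group $H_2(Y)$ is infinite cyclic, generated by
$[C]$.
\end{proposition}

\begin{proof}
The Euler characteristic of $Y$ is that of the fixed set of the circle action,
which is $E$.

The surface $S$ is simply connected and $e$ is primitive. Hence $P$ is simply
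connected, and the homology sequence of the disc bundle modulo $P$ reads
\begin{equation}\label{gysin}
0\longrightarrow H_2(P)\longrightarrow H_2(S)\stackrel{e}{\longrightarrow}\Z
\longrightarrow0.
\end{equation}

The hypersurface $V=\{v=0\}\subset W$ is a disc bundle over $E$. Its complement
retracts onto $\{|v|=1\}\cong P$ by increasing $|v|$. In particular, $W$ is
simply connected. By the Thom isomorphism, $H_3(W,W\setminus V)=H_1(E)=0$, and
$H_2(W,W\setminus V)=\Z$ is generated by a disc transversal to $V$. Take this
disc through a point with $u\neq0$. Then the map $v\colon W\to M^*$ sends it to
a disc transversal to the zero section. Comparing the sequence of the pair
$(W,W\setminus V)$ with \eqref{gysin}, we see that the projection induces an
isomorphism $H_2(W)\cong H_2(S)$.

Since $W$ and $P$ are simply connected, $\pi_1(Y)=\Z$ is generated by any loop
which crosses $P$ once. The loop $\eta\in[0,1]$ does so. The Mayer--Vietoris
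sequence of the gluing is
\[
H_2(P)\xrightarrow{\ \alpha^{-1}_*-\beta^{-1}_*\ }H_2(W)
\longrightarrow H_2(Y)\longrightarrow H_1(P)=0.
\]
Under our identifications, the first arrow is the restriction of
$\phi_*^{-1}-\Id$ to $\ker e\subset H_2(S)$. The operator $\phi_*^{-1}-\Id$ is
invertible on $H_2(S)$. So $H_2(Y)\cong\Z$ is generated by the image of
$(\phi_*^{-1}-\Id)d$, for any $d\in H_2(S)$ with $e(d)=\pm1$.

The circle $P_o$ bounds a 2-chain $\Delta$ in $P$. Closing $\Delta$ up by the
unit disc of $M_o$ gives a cycle which meets the zero section once. Hence the
projection $d$ of $\Delta$ to $S$ satisfies $e(d)=\pm1$. Let $W_o$ be the
annulus over $o$. The cycle $W_o-\alpha^{-1}(\Delta)+\beta^{-1}(\Delta)$ in $W$
maps to $C$ in $Y$, and to $-(\phi_*^{-1}-\Id)d$ in $H_2(S)$. Thus $[C]$ is a
generator.
\end{proof}

\section{Replacing an elliptic curve by a Hopf surface}\label{sec_surgery}

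\subsection{The linear model}

Choose a matrix $B_0$ with $\exp(2\pi iB_0)=A$, and put $c=\|B_0\|$. For an
integer $N$, let
\[
B=N\cdot\Id+B_0,\qquad G=\exp(-2\pi bB).
\]
We take $N>4c+12$, and so large that $\|G\|<1$. Then
$H=(\C^2\setminus0)/\langle G\rangle$ is a Hopf surface, diffeomorphic to
$S^1\times S^3$.

On $(\C^2\setminus0)\times\C$, consider the functions
\[
\zeta=\exp(-2\pi i\eta B)\,z,\qquad t=e^{2\pi i\eta}.
\]
They identify the quotient by the first relation in \eqref{normal} with
$(\C^2\setminus0)\times\C^*$. The second relation becomes
$(\zeta,t)\sim(G\zeta,e^{2\pi b}t)$, which also makes sense for $t=0$. The
quotient
\[
\hat\nu=\bigl((\C^2\setminus0)\times\C\bigr)\big/
\bigl((\zeta,t)\sim(G\zeta,e^{2\pi b}t)\bigr)
\]
is a line bundle over $H$. We have obtained an isomorphism of the complements
of the zero sections,
\[
\Theta\colon\hat\nu\setminus H\longrightarrow\nu\setminus C.
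\]

To estimate $\Theta$, we write it in bounded charts. Represent the points of
$\hat\nu$ by pairs $(\zeta,t)$, with $\zeta$ in a fixed relatively compact open
subset of $\C^2\setminus0$. Near a point with $t\neq0$, choose a branch of
$\eta=(2\pi i)^{-1}\log t$ with $|\operatorname{Re}\eta|<1$. Choose also an
integer $k$ such that $\tilde\eta=\eta-ikb$ satisfies
$|\operatorname{Im}\tilde\eta|<b$. Then
\begin{equation}\label{theta}
\Theta(\zeta,t)=(t^NT\zeta,\ \tilde\eta),\qquad T=\exp(2\pi i\eta B_0),
\end{equation}
and
\begin{equation}\label{Tbound}
\|T^{\pm1}\|\leq\mathrm{const}\cdot\max(|t|,|t|^{-1})^c.
\end{equation}
Since $N>c$, it follows that a sequence in $\hat\nu\setminus H$ approaches $H$
if and only if its image approaches $C$.

\subsection{Extension of the complex structure}

Let $\Psi\colon\nu\to Y$ be a smooth tubular neighbourhood of $C$. This means
that $\Psi$ is an open embedding which induces the identity on $C$ and on its
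normal bundle. Define
\[
X_N=(Y\setminus C)\cup\hat\nu,
\]
where $\hat\nu\setminus H$ is identified with its image under $\Psi\Theta$. By
the conclusion of the previous subsection, $X_N$ is a compact Hausdorff
manifold. It is the disjoint union of $Y\setminus C$ and $H$.

\begin{proposition}\label{surgery}
The complex structure of $Y\setminus C$ extends to $X_N$, and the Hopf surface
$H$ becomes a complex submanifold. Moreover:
\begin{description}
\item[(i)] the $\C^*$-action on $Y\setminus C$ extends holomorphically to $X_N$;
\item[(ii)] the form $\vartheta$, extended by zero along $H$, is a closed form
of class $C^1$ on $X_N$;
\item[(iii)] the form $\Omega^{\otimes18}$ extends to a holomorphic section of
$K_{X_N}^{18}$, which vanishes along $H$ to order at least $18(N-c-3)$.
\end{description}
\end{proposition}

\begin{proof}
{\bf Step 1:} We compare the two complex structures on $\nu$. Write $O_k$ for a
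smooth function which vanishes to order at least $k$ along $z=0$. In the
coordinates $(z,\eta)$ on $\nu$ and on $Y$, we have
$\Psi(z,\eta)=(z+O_2,\ \eta+O_1)$. Hence $d\Psi-\Id$ is a real block matrix of
the shape
\begin{equation}\label{shape}
\begin{pmatrix}O_1&O_2\\ O_0&O_1\end{pmatrix}.
\end{equation}
The upper right block of $d\Psi^{-1}$ is $O_2$, so multiplication by
$d\Psi^{-1}$ on the left preserves this shape. Let $J_Y$ and $J_\nu$ be the
complex structures of $Y$ and $\nu$. In our coordinates both are given by the
same constant block diagonal matrix. Therefore $d\Psi^{-1}-\Id$ and
\[
R=\Psi^*J_Y-J_\nu=d\Psi^{-1}\,[J_\nu,\,d\Psi-\Id]
\]
also have the shape \eqref{shape}.

\medskip

{\bf Step 2:} We pull $R$ back by $\Theta$, for small $t\neq0$. Say that a
function of $(\zeta,t)$ has {\bf order $a$} if, for every $j\geq0$, its real
partial derivatives of order $j$ are bounded by
$\mathrm{const}\cdot|t|^{a-j}$. The constants may depend on $j$ and $N$, but
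not on the local choices in \eqref{theta}. Orders add under multiplication.

By \eqref{Tbound} and the equation $t\,dT/dt=B_0T$, the matrices $T^{\pm1}$
have order $-c$. So $z=t^NT\zeta$ has order $N-c$, while $\tilde\eta$ has order
$0$. By the chain rule, smooth functions of $(z,\tilde\eta)$ have order $0$. By
Taylor's formula, a function $O_k$ has order $k(N-c)$.

Differentiating \eqref{theta}, we get $d\Theta=DZ$, where
\[
D=\begin{pmatrix}t^N\Id&0\\0&1\end{pmatrix},\quad
Z=\begin{pmatrix}T&t^{-1}TB\zeta\\0&(2\pi it)^{-1}\end{pmatrix},\quad
Z^{-1}=\begin{pmatrix}T^{-1}&-2\pi iB\zeta\\0&2\pi it\end{pmatrix}.
\]
The matrix $Z$ has order $-c-1$, and $Z^{-1}$ has order $-c$. By \eqref{shape},
the diagonal blocks of $D^{-1}RD$ have order $N-c$. Its upper right block has
order $2(N-c)-N$, and its lower left block has order $N$. It follows that
\[
\Theta^*R=Z^{-1}(D^{-1}RD)Z
\]
has order $N-4c-1>11$.

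\medskip

{\bf Step 3:} By Step 2, the tensor $\Theta^*R$ extends by zero to a tensor of
class $C^{10}$ on $\hat\nu$. As $\Theta$ is holomorphic, the complex structure
induced from $Y$ on $\hat\nu\setminus H$ is $J=J_{\hat\nu}+\Theta^*R$. So $J$
extends to an almost complex structure of class $C^{10}$ on $X_N$. Its
Nijenhuis tensor vanishes by continuity.

This regularity suffices for the Newlander--Nirenberg theorem (\cite{NN},
\cite{NW}): there are $J$-holomorphic charts, of class at least $C^2$. They
make $X_N$ a complex manifold. Along $H$ we have $J=J_{\hat\nu}$, so $H$ is a
complex submanifold with its original complex structure.

\medskip

{\bf Step 4:} We prove (i). The vector field $\partial_\eta$ on $\nu$
corresponds to $2\pi i\,(t\partial_t-(B\zeta)\cdot\partial_\zeta)$, which
extends over $H$. We identify holomorphic vector fields with their real parts.
By Step 1, the field $\Psi^*\xi$ differs from $-\ell^{-1}\partial_\eta$ by a
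field with components $(O_2,O_1)$. Applying $Z^{-1}D^{-1}$ to this difference
gives a field of order $N-3c>0$. Thus $\xi$ extends continuously over $H$, and
the extension is holomorphic by the Riemann extension theorem. Its flow is
complete, and has period $2\pi i$ on a dense set, hence everywhere.

\medskip

{\bf Step 5:} We prove (ii) and (iii). Each monomial of a smooth form of degree
at least $3$ on $\nu$ contains at most two of the factors $d\eta,d\bar\eta$,
and at least one factor $dz_j$ or $d\bar z_j$. The pullbacks of these factors
have orders $-1$ and $N-c-1$ respectively. So the pullback of the form has
order $N-c-3$.

Applied to $\Psi^*\vartheta$, this shows that the extension by zero is of class
$C^1$ in holomorphic charts. It is closed by continuity. Near each point of
$C$, the section $\Omega^{\otimes18}$ is the 18th power of a holomorphic
3-form. Its norm on $X_N$ is therefore bounded by
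$\mathrm{const}\cdot|t|^{18(N-c-3)}$. Since $|t|$ is comparable to the distance
from $H$, the Riemann extension theorem gives (iii).
\end{proof}

\section{Six-spheres of Kodaira dimension zero: the proof}\label{sec_proof}

\subsection{Topology, divisors and pluricanonical forms}

\begin{theorem}\label{main}
The complex manifold $X=X_N$ is diffeomorphic to $S^6$. Its only irreducible
divisor is $H$. One has $K_X^{18}\cong\mathcal O(mH)$ with $m>0$, and
$\kappa(X)=0$. The manifolds $X_N$ belong to infinitely many isomorphism
classes.
\end{theorem}

In {\bf Step 1} we show that $X$ is simply connected, and in {\bf Step 2} that
it is a sphere. In {\bf Step 3} the vanishing of $H^4(X,\R)$ forces every
divisor to be $\C^*$-invariant. {\bf Step 4} excludes invariant divisors other
than $H$, and {\bf Step 5} deals with the canonical bundle.

\begin{proof}
{\bf Step 1:} The curve $C$ has real codimension $4$, so $Y\setminus C$ has the
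same $\pi_1$ and $H_2$ as $Y$. The group $\pi_1(X)$ is a quotient of
$\pi_1(X\setminus H)=\pi_1(Y)$, in which a small loop around $H$ is trivial.
Along such a loop $\zeta$ is constant and $\eta$ increases by $1$. By
Proposition \ref{homology}, the loop generates $\pi_1(Y)$. Hence $\pi_1(X)=1$.

\medskip

{\bf Step 2:} Consider the Mayer--Vietoris sequence
\begin{multline*}
H_2(\nu\setminus C)\longrightarrow H_2(Y\setminus C)\oplus H_2(\hat\nu)
\longrightarrow H_2(X)\\
\longrightarrow H_1(\nu\setminus C)\longrightarrow
H_1(Y\setminus C)\oplus H_1(\hat\nu)\longrightarrow0.
\end{multline*}
The space $\nu\setminus C$ retracts onto an $S^3$-bundle over $C$, so it has
the same $H_1$ and $H_2$ as $C$. The space $\hat\nu$ retracts onto
$S^1\times S^3$. The first arrow is onto, because $[C]$ generates $H_2(Y)$ and
$H_2(\hat\nu)=0$. The map of the groups $H_1$ is a surjection $\Z^2\to\Z^2$, so
it is injective. Therefore $H_2(X)=0$.

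By Poincar\'e duality, $H_4(X)=H_5(X)=0$ and $H_3(X)$ is free. Since
\[
\chi(X)=\chi(Y)-\chi(C)+\chi(H)=2,
\]
we get $H_3(X)=0$. Thus $X$ is a homotopy six-sphere. Every smooth homotopy
six-sphere is diffeomorphic to $S^6$ (\cite{Sm}, \cite{KM}).

\medskip

{\bf Step 3:} Let $D\neq H$ be an irreducible divisor in $X$. The form
$\vartheta$ is closed on $X$ by Proposition \ref{surgery}, and $H^4(X,\R)=0$.
Hence $\int_D\vartheta=0$. By Lemma \ref{forms}, the field $\xi$ is tangent to
$D$ at all smooth points of $D\setminus H$. By the Remmert--Stein theorem, the
closure of $D\setminus H\subset Y\setminus C$ is a divisor $D'\subset Y$. It is
$\C^*$-invariant.

\medskip

{\bf Step 4:} By invariance, $D'\cap\mathcal A$ is the preimage of a curve
$\Gamma\subset S$, possibly empty. For $x\notin E$, formula \eqref{return}
shows that the fibres of $\mathcal A$ over $x$ and $\phi(x)$ lie in one orbit.
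So $\Gamma$ and $\phi^{-1}(\Gamma)$ agree outside the irreducible curve $E$.
They have the same number of components, and therefore coincide.

Since $\phi^*-\Id$ is invertible, $[\Gamma]=0$, and $\Gamma$ is empty. Every
non-constant orbit meets $\mathcal A$, so $D'$ lies in the fixed set. This is
impossible, because the fixed set is a curve. Thus $H$ is the only irreducible
divisor in $X$.

\medskip

{\bf Step 5:} The level sets of a non-constant meromorphic function would give
infinitely many irreducible divisors. So all meromorphic functions on $X$ are
constant, and $\dim H^0(X,K_X^n)\leq1$ for all $n$. By Proposition
\ref{surgery}, the bundle $K_X^{18}$ has a non-zero section with divisor $mH$,
where $m\geq18(N-c-3)$. Hence $\kappa(X)=0$. This section is unique up to a
scalar, so $m$ is an invariant of the complex manifold $X_N$. It tends to
infinity with $N$, which proves the last assertion.
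\end{proof}

\subsection{Entropy of the action}

\begin{theorem}\label{entropy}
The action of $\C^*$ on $X=X_N$ has fixed points. Every $\tau\in\C^*$ with
$|\tau|\neq1$ acts on $X$ with positive topological entropy.
\end{theorem}

\begin{proof}
The fixed curve of $Y$ is disjoint from $C$, so it lies in $X$.

Let $\mu$ be the measure of Proposition \ref{cantat}. Its entropy is
$5\log\lambda$. By \eqref{integrable}, the return time $r\geq\log4$ in
\eqref{return} is $\mu$-integrable, and in particular $\mu(E)=0$. So the
$\phi$-invariant set
\[
S'=S\setminus\Bigl(\{o\}\cup\bigcup_{k\in\Z}\phi^k(E)\Bigr)
\]
has full measure. Lift $\mu$ to a probability measure $\tilde\mu$ on
$P|_{S'}$, using the Haar measure on the fibres. The return map $\Phi$
preserves $\tilde\mu$ and has $(\phi,\mu)$ as a factor. Hence
$h_{\tilde\mu}(\Phi)\geq5\log\lambda$.

The map $(w,t)\mapsto e^tw$, defined for $x\in S'$, $w\in P_x$ and
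$0\leq t<r(x)$, is injective and takes values in $Y\setminus C\subset X$. It
identifies the suspension flow of $\Phi$ under the roof function $r$ with the
action of $\R^{>0}$ on an invariant Borel subset of $X$. The normalized measure
$\tilde\mu\times dt$ becomes an invariant probability measure on $X$. By
Abramov's formula \cite{Ab}, the entropy of $e^t$ for this measure is
$|t|\,h_{\tilde\mu}(\Phi)/\int r\,d\mu$. The variational principle gives
\[
h_{top}(e^t)\geq\frac{5\,|t|\log\lambda}{\int_S r\,d\mu}>0
\qquad\text{for }t\neq0.
\]

Finally, choose a metric on $X$ which is invariant under the unit circle. For
all $n$ and all $x,x'\in X$, the distance between $\tau^nx$ and $\tau^nx'$
equals the distance between $|\tau|^nx$ and $|\tau|^nx'$. Therefore $\tau$ and
$|\tau|$ have the same topological entropy.
\end{proof}

\end{document}
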